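# Approximate Counting on Graphs of Bounded Mim-Width Without a Decomposition

Claude

*Autonomous unpublished manuscript*

### Polynomial-Size Circuits for Graphs that Resemble Interval Graphs

**Abstract.** Many problems become tractable on graphs of bounded simultaneous interval number, thinness or, most generally, mim-width. The standard algorithms expect a representation of the graph as part of the input, and optimal representations are NP-hard to find. We show that the whole solution space can be constructed from the graph alone. For every fixed formula of distance neighborhood logic and every $n$-vertex graph of mim-width at most $w$, we compute in time $n^{O(w^4\log w)}$ a decomposable circuit (DNNF) that accepts exactly the solutions. This logic captures all locally checkable vertex subset and partitioning problems. Consequently, on every class of bounded mim-width, there is a fully polynomial randomized approximation scheme and a polynomial-time approximate sampler for weighted independent sets, dominating sets, colorings with a fixed number of colors, and all other structures definable in the logic. At this level of generality approximation is unavoidable: exact counting is #P-hard for a fixed formula, already on interval graphs.

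**Keywords:** mim-width, simultaneous interval number, approximate counting, knowledge compilation, VC-dimension

## 1 Introduction

On an interval graph, a single sweep over the interval model solves many problems that are hard in general. Often the same sweep also counts the solutions or draws one at random. As an interval model can be found in linear time, it makes no difference whether the model is part of the input.

Several width parameters carry these algorithms over to larger classes. Beisegel et al. [4] introduced the *simultaneous interval number* $\mathsf{si}(G)$. Here every vertex receives an interval and a set of labels, two vertices are adjacent exactly when both their intervals and their label sets meet, and $\mathsf{si}(G)$ is the least number of labels needed. An older parameter is the *thinness* [20]. Both are upper bounds on the *mim-width* of Vatshelle [25]; see [4, 9]. Given a decomposition of mim-width $w$, every locally checkable vertex subset or partitioning problem can be solved in time $n^{O(w)}$ [11]. Bergougnoux, Dreier and Jaffke [7] extended this to all problems definable in *distance neighborhood logic* (DN logic), even with additional predicates for connectivity and acyclicity.

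For these parameters it does matter whether a decomposition is given. Computing the simultaneous interval number is NP-hard, and the first open question in [4] is whether an approximate representation can be found efficiently when the number is bounded. For mim-width, even recognizing graphs of constant width is NP-hard [6, 13]. This suggests looking for algorithms that never construct a decomposition. The closest result we know of is due to Bergougnoux, Korhonen and Razgon [8]. They solve Independent Set in time $n^{O(w\log^2 n)}$ without a decomposition, even for the more general parameter sim-width, and list polynomial time for bounded mim-width as an open problem.

Counting and sampling ask for more than optimization, since no solution can be discarded in favor of a better one. In general graphs, even approximating the number of independent sets is NP-hard [14]. Local Markov chains need no decomposition and work well when the bipartite pathwidth is bounded [15], but they mix slowly on complete bipartite graphs, which have mim-width 1. Another approach is to compile all solutions into a circuit in *decomposable negation normal form* (DNNF) [12]. Dynamic programs along a given decomposition yield such circuits; see, e.g., [10]. Their solutions can be counted approximately, as shown by Arenas et al. [3] for circuits that follow a fixed tree and by Meel and de Colnet [22] in general. Thus the task is to build a small circuit when no decomposition is available.

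**Our Contribution.** We do this in polynomial time for every fixed bound on the mim-width. The main result is stated for a general type of local constraints in Section 2 and is proved in Sections 3 and 4. In Section 5 we extend it to DN logic. Section 6 derives the algorithms for counting and sampling and shows that exact counting is #P-hard. The results are summarized in Table 1.

**Table 1.** Results for a fixed DN formula on graphs of mim-width at most $w$, where $\gamma$ is the permitted error. No decomposition is given. The bounds also hold with the simultaneous interval number or the thinness in place of $w$.

| task | complexity | reference |
|---|---|---|
| circuit for all solutions | $n^{O(w^4\log w)}$ | Theorem 5.3 |
| approximate counting and sampling | $n^{O(w^4\log w)}\gamma^{-O(1)}$ | Theorem 6.2 |
| optimization; delay of enumeration | $n^{O(w^4\log w)}$ | Corollary 6.3 |
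| exact counting | #P-hard on interval graphs, for some formula | Theorem 6.5 |

The proof has two steps. First, for every solution and every cut of an unknown decomposition, a bounded amount of guessed information makes the two sides of the cut independent. This step combines an averaging argument in the spirit of [8] with the duality and sampling method behind $(p,q)$-theorems [2, 21]. Second, old guesses can be forgotten, although they exclude vertices all over the graph. Without this, the guesses would pile up along the recursion and the circuit would have quasi-polynomial size. The idea of distributing old information evenly among subproblems comes from approximation algorithms for treewidth and hypertree width [24, 1]. What makes it work here is a gap between two thresholds in the first step.

**Definitions and Notation.** Graphs are finite, simple and undirected, and have at least two vertices. We write $N(v)$ for the open neighborhood of $v$ and $N(Z)=\bigcup_{z\in Z}N(z)$. Logarithms have base 2.

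Let $A$ be a set of vertices. A *crossing pair* of $A$ is an ordered pair $(u,v)$ of adjacent vertices, exactly one of which lies in $A$. By $\mathsf{mim}(A)$ we denote the largest size of an induced matching in the bipartite graph formed by the edges between $A$ and its complement. A *layout* of a graph is a rooted binary tree whose leaves are the vertices. For a node $t$, let $A_t$ be the set of leaves below $t$. The *width* of the layout is $\max_t\mathsf{mim}(A_t)$, and the *mim-width* of the graph is the least width of a layout. Upper bounds $w$ on the width are always taken to be at least 2.

A set $S$ is *shattered* by a set system if every subset of $S$ is the intersection of $S$ with a member of the system. The *VC-dimension* is the largest size of a shattered set.

## 2 Local Systems and Circuits

We use a formulation in which several binary decisions may belong to one vertex of the original graph.

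**Definition 2.1.** A *local system* consists of a graph $H$, a partition of $V(H)$ into *cells* of size at most $k$, an integer $d\ge1$, and a list of *allowed states* for each cell. The *state* of a cell $C$ under a set $X\subseteq V(H)$ records, for each $v\in C$, whether $v\in X$ and the number $\min\{d,|N(v)\cap X|\}$. The set $X$ is a *solution* if the state of every cell is allowed.

For example, independent sets and dominating sets are the solutions of local systems with $k=d=1$. A *region* is a union of cells. A *layout* of a local system is a rooted binary tree whose leaves are the cells. Then $A_t$ is the region formed by the cells below $t$, and the width is defined as before.

**Definition 2.2.** A *circuit* on a finite ground set is an acyclic network of gates. Each gate has a *scope*, which is a subset of the ground set, and *accepts* a family of subsets of its scope.

- An *input gate* has a scope $\{v\}$ and accepts either only $\{v\}$ or only $\emptyset$.
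- The inputs of an *$\vee$-gate* have the same scope as the gate. It accepts the sets accepted by at least one input.
- The scopes of the inputs of an *$\wedge$-gate* partition its scope. It accepts all unions formed by taking one accepted set from each input.

The circuit accepts the sets accepted by its output gate, whose scope is the ground set.

An $\vee$-gate without inputs accepts nothing. An $\wedge$-gate without inputs has empty scope and accepts $\emptyset$. If sets are read as truth assignments, these circuits are the smooth DNNF circuits.

**Problem 1** (Compilation Without a Layout).
**Input:** A local system and an integer $w$ such that the system has a layout of width at most $w$. The layout is not given.
**Task:** Compute a circuit that accepts exactly the solutions.

**Theorem 2.3.** *Problem 1 can be solved deterministically in time $n^{O(dkw^4\log w)}$, where $n=|V(H)|$. If the system has no layout of width at most $w$, the computed circuit still accepts only solutions.*

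For the proof, we fix a local system and a layout of width at most $w$. The layout is used only in the analysis. We also fix the constants

$$W=2w,\qquad \delta=\frac1{16W},\qquad \varepsilon=\frac{\delta}{4W},\qquad \eta=\frac{\delta}{8},\qquad p=\frac{12}{\eta}.$$

## 3 Cuts Without Large Induced Matchings

### 3.1 Basic Properties

The first lemma is well known; see [5].

**Lemma 3.1.** *If $\mathsf{mim}(A)\le W$ and $Z\subseteq A$, then there is a set $Z'\subseteq Z$ with $|Z'|\le W$ and $N(Z')\setminus A=N(Z)\setminus A$.*

*Proof.* Take an inclusion-minimal set $Z'\subseteq Z$ satisfying the equation. Each of its vertices has a neighbor outside $A$ that is adjacent to no other vertex of $Z'$. These edges form an induced matching across the cut. ∎

**Lemma 3.2.** *The set system $\{N(v):v\in V(H)\}$ has VC-dimension at most $6kw$.*

*Proof.* Otherwise there is a shattered set $S$ of $6w+1$ vertices from distinct cells. Let $t$ be a lowest node with $|A_t\cap S|\ge2w+1$. Each child of $t$ has at most $2w$ vertices of $S$ below it, so $|S\setminus A_t|\ge2w+1$.

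Choose distinct vertices $a_1,\dots,a_{2w+1}\in S\cap A_t$ and $b_1,\dots,b_{2w+1}\in S\setminus A_t$. For each $i$, choose a vertex $y_i$ with $N(y_i)\cap S=\{a_i,b_i\}$. At least $w+1$ of the $y_i$ lie on the same side of the cut. Together with the corresponding vertices $a_i$ or $b_i$ on the other side, they form an induced matching of size $w+1$ across the cut, a contradiction. ∎

Next we cut the layout into a bounded number of light pieces.

**Lemma 3.3.** *Assign nonnegative weights of total at most 3 to the cells. Then $V(H)$ can be partitioned into at most $p$ regions such that each of them, say $A$, satisfies $\mathsf{mim}(A)\le W$ and is a single cell or has weight at most $\eta$.*

*Proof.* Process the layout from the leaves upward. Mark a node if the cells below it that are not below an already marked node have total weight more than $\eta$. Fewer than $3/\eta$ nodes are marked. Let $M$ consist of the marked nodes, their lowest common ancestors, and the root. Then $M$ is closed under lowest common ancestors and $|M|\le6/\eta$.

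Each leaf in $M$ forms a part by itself. For each child $t\notin M$ of a node of $M$, we form a part from the cells whose path to $t$ avoids $M$. After discarding empty parts, this is a partition into at most $2|M|\le p$ regions.

The part belonging to $t$ has weight at most $\eta$, since $t$ was not marked. As $t\notin M$ and $M$ is closed under lowest common ancestors, there is at most one topmost node $s\in M$ below $t$. Hence the part is $A_t$ or $A_t\setminus A_s$. An induced matching across the cut of $A_t\setminus A_s$ splits into one across the cut of $A_t$ and one across the cut of $A_s$. Its size is therefore at most $2w$. ∎

### 3.2 Separating the Two Sides of a Cut

For a sequence $Q$ and a set $S$, let $Q(S)$ be the fraction of the entries of $Q$ that lie in $S$. We use the following theorem on relative approximations.

**Theorem 3.4** (Li, Long and Srinivasan [19]; see also [16]). *There is an absolute constant $c_0$ with the following property. Let $\mu$ be a probability measure on a finite set that carries a set system of VC-dimension at most $h$, where $h\ge1$. Let $0<\theta\le1/2$ and let $m\ge c_0(h/\theta)\log(1/\theta)$ be an integer. Then there is a sequence $Q$ of $m$ points from the support of $\mu$ such that every set $S$ of the system satisfies*

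$$|Q(S)-\mu(S)|\le\tfrac12\max\{\theta,\mu(S)\}.$$

Let $m$ be the least integer permitted by this theorem for $h=6kw$ and $\theta=\varepsilon/4$. Thus $m=O(kw^3\log w)$. A *sample* is a sequence of $m$ elements of $V(H)\cup\{\bot\}$, where $\bot$ is a dummy element that lies in no neighborhood. A vertex $u$ is *heavy* for a sample $Q$ if $Q(N(u))\ge\delta$, and *light* for $Q$ if $Q(N(u))\le\varepsilon$.

The next lemma is a weighted form of Turán's theorem for the edges of a cut.

**Lemma 3.5.** *Let $\mathsf{mim}(A)\le W$. If $(u,v)$ and $(u',v')$ are drawn independently from the same distribution on the crossing pairs of $A$, then $uv'\in E(H)$ with probability at least $4\delta$.*

*Proof.* Call the pairs *linked* if $uv'$ or $u'v$ is an edge. Every pair is linked to itself. Pairwise unlinked pairs whose first vertices lie on the same side form an induced matching across the cut. So there are at most $2W$ pairwise unlinked pairs.

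Repeatedly choose a remaining pair for which the remaining pairs linked to it have the least total probability, and remove all of these as one group. The chosen pairs are pairwise unlinked. Thus we obtain $r\le2W$ groups, with probabilities $q_1,\dots,q_r$ that sum to 1. By the minimal choice, every pair in the $i$-th group is linked to pairs of total probability at least $q_i$. Hence two random pairs are linked with probability at least $\sum_iq_i^2\ge1/(2W)$. By symmetry, $uv'$ is an edge with probability at least $1/(4W)=4\delta$. ∎

We can now show that, relative to any set $X$, all edges of a cut are controlled by a few vertices of $X$ and one sample.

**Lemma 3.6.** *Let $\mathsf{mim}(A)\le W$ and $X\subseteq V(H)$. There are a set $R\subseteq X$ with $|R|\le m$ and a sample $Q$ such that*

1. *every vertex of $X$ is light for $Q$, and*
2. *for every crossing pair $(u,v)$ of $A$, the vertex $u$ is heavy for $Q$ or $v$ has a neighbor in $R$.*

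*Proof.* If there are no crossing pairs, take $R=\emptyset$ and $Q=(\bot,\dots,\bot)$. Otherwise, let $\mathcal K$ be the set of pairs $(\xi,\mu)$ of nonnegative measures on $V(H)$, each of total mass at most 1, such that $\xi$ is supported on $X$ and $\mu(N(x))\le\varepsilon/2$ for all $x\in X$. This is a nonempty polytope. The *payoff* of $(\xi,\mu)$ on a crossing pair $(u,v)$ is

$$\frac{8\delta}{\varepsilon}\,\xi(N(v))+\mu(N(u)).$$

Consider any distribution on crossing pairs $(u,v)$, and let $\nu$ be the distribution of $v$. If $\nu(N(x))>\varepsilon/2$ for some $x\in X$, then the point mass at $x$ together with $\mu=0$ has expected payoff more than $4\delta$. Otherwise $(0,\nu)\in\mathcal K$, and this choice has expected payoff at least $4\delta$ by Lemma 3.5. By the minimax theorem, a single element $(\xi,\mu)\in\mathcal K$ has payoff at least $4\delta$ on every crossing pair. Hence every crossing pair $(u,v)$ satisfies

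$$\xi(N(v))\ge\varepsilon/4\qquad\text{or}\qquad\mu(N(u))\ge2\delta.$$

Turn $\xi$ and $\mu$ into probability measures by placing the missing mass on $\bot$. By Lemma 3.2, we may apply Theorem 3.4 with $\theta=\varepsilon/4$ to both. Let $R$ be the set of vertices in the sequence obtained for $\xi$, and let $Q$ be the sequence obtained for $\mu$.

If $\xi(N(v))\ge\varepsilon/4$, then $R$ meets $N(v)$. If $\mu(N(u))\ge2\delta$, then $Q(N(u))\ge\delta$. Finally, $Q(N(x))\le\varepsilon/2+\varepsilon/4\le\varepsilon$ for all $x\in X$. ∎

**Corollary 3.7.** *Let $\mathsf{mim}(A)\le W$ and $X\subseteq V(H)$. There are a set $R_A\subseteq X$ with $|R_A|\le dm$ and a set $\mathcal Q_A$ of at most $d$ samples such that*

1. *every vertex of $X\setminus R_A$ is light for all samples in $\mathcal Q_A$, and*
2. *for every crossing pair $(u,v)$ of $A$, the vertex $u$ is heavy for some sample in $\mathcal Q_A$ or $v$ has at least $d$ neighbors in $R_A$.*

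*Proof.* For $i=1,\dots,d$, apply Lemma 3.6 to $X\setminus(R_1\cup\dots\cup R_{i-1})$ and obtain $R_i$ and $Q_i$. Put $R_A=R_1\cup\dots\cup R_d$ and $\mathcal Q_A=\{Q_1,\dots,Q_d\}$. The first property is immediate. If $u$ is heavy for no $Q_i$, then $v$ has a neighbor in each of the disjoint sets $R_i$. ∎

## 4 Constructing the Circuit

### 4.1 Descriptions and Subproblems

A *description* $\sigma=(R,\mathcal Q)$ consists of a set $R$ of vertices, called *pins*, and a set $\mathcal Q$ of samples. The pins are the vertices that we have decided to put into the solution. The vertices that we have decided to leave out form the set

$$P_\sigma=\{u\in V(H)\setminus R: u\text{ is heavy for some }Q\in\mathcal Q\}.$$

For a region $U$, let $\mathsf{Sol}(U,\sigma)$ be the family of all $Y\subseteq U$ such that $R\cap U\subseteq Y$, $Y\cap P_\sigma=\emptyset$, and every cell in $U$ has an allowed state under $Y\cup R$. The solutions of the system are the members of $\mathsf{Sol}(V(H),(\emptyset,\emptyset))$.

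An ordered pair $(u,v)$ of adjacent vertices is *live* for $\sigma$ if $u\notin R\cup P_\sigma$ and $v$ has fewer than $d$ neighbors in $R$. Only for a live pair can the decision about $u$ still change the number recorded at $v$. The *blocks* of $\sigma$ are the classes of the finest partition of $V(H)$ into regions that does not separate the two vertices of any live pair.

A *subproblem* is a pair $(U,\sigma)$ in which $U$ is a block of $\sigma$ or $U=V(H)$. A description $\sigma^*=(R^*,\mathcal Q^*)$ is an *extension* of this subproblem if

$$R\subseteq R^*,\qquad\mathcal Q\subseteq\mathcal Q^*,\qquad R^*\setminus R\subseteq U\setminus P_\sigma.$$

In this case $P_\sigma\subseteq P_{\sigma^*}$, and every pair that is live for $\sigma^*$ is live for $\sigma$. Hence $U$ is a union of blocks of $\sigma^*$.

**Lemma 4.1.** *Let $\sigma^*$ be an extension of $(U,\sigma)$. Then $\mathsf{Sol}(U,\sigma^*)\subseteq\mathsf{Sol}(U,\sigma)$. Furthermore, a set $Y\subseteq U$ belongs to $\mathsf{Sol}(U,\sigma^*)$ if and only if $Y\cap K\in\mathsf{Sol}(K,\sigma^*)$ for every block $K\subseteq U$ of $\sigma^*$.*

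*Proof.* If $Y\in\mathsf{Sol}(U,\sigma^*)$, then $R^*\setminus R\subseteq Y$, and so $Y\cup R^*=Y\cup R$. Together with $P_\sigma\subseteq P_{\sigma^*}$, this gives the first statement.

For the second, we may assume that $R^*\cap U\subseteq Y$ and $Y\cap P_{\sigma^*}=\emptyset$, since both sides require this. Let $v$ lie in a block $K\subseteq U$. Either $v$ has at least $d$ neighbors in $R^*$, or every neighbor of $v$ in $Y\setminus R^*$ forms a live pair with $v$ and thus lies in $K$. Hence each cell in $K$ has the same state under $Y\cup R^*$ as under $(Y\cap K)\cup R^*$. ∎

Two descriptions $\sigma=(R,\mathcal Q)$ and $\sigma'=(R',\mathcal Q')$ *agree on* a region $K$ if

- (A1) $R\cap K=R'\cap K$,
- (A2) $\min\{d,|N(v)\cap R|\}=\min\{d,|N(v)\cap R'|\}$ for all $v\in K$, and
- (A3) $P_\sigma\cap K=P_{\sigma'}\cap K$.

**Lemma 4.2.** *If $\sigma$ and $\sigma'$ agree on $K$, then $\mathsf{Sol}(K,\sigma)=\mathsf{Sol}(K,\sigma')$, and the two descriptions have the same live pairs with both vertices in $K$.*

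*Proof.* By (A1) and (A3), both descriptions force and exclude the same vertices of $K$. For $Y\subseteq K$ we have $Y\setminus R=Y\setminus R'$ and

$$|N(v)\cap(Y\cup R)|=|N(v)\cap R|+|N(v)\cap(Y\setminus R)|.$$

By (A2), the cells in $K$ therefore have the same states under $Y\cup R$ and $Y\cup R'$. The statement on live pairs follows directly from the definition. ∎

### 4.2 The Gates

Let $c=2(pd+W)$. A description is *small* if it has at most $cm$ pins and at most $c$ samples. Let $\mathcal D$ be the set of all descriptions with at most $2cm$ pins and at most $2c$ samples. Then $|\mathcal D|=n^{O(cm)}$, where $cm=O(dkw^4\log w)$.

For every subproblem $(U,\sigma)$ with $\sigma\in\mathcal D$ and every $\ell\in\{0,\dots,2\lceil\log n\rceil\}$, we create a gate $g_\ell(U,\sigma)$ with scope $U$. If $U$ is a single cell, the gate accepts exactly $\mathsf{Sol}(U,\sigma)$. It is built by listing the at most $2^k$ members of this family. If $U$ has more than one cell, then $g_0(U,\sigma)$ accepts nothing, and for $\ell\ge1$ we put

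$$g_\ell(U,\sigma)=\bigvee_{\sigma^*}\ \bigwedge_{K}\ \bigvee_{\sigma'}\ g_{\ell-1}(K,\sigma').\tag{1}$$

Here

- $\sigma^*$ ranges over the extensions of $(U,\sigma)$ in $\mathcal D$,
- $K$ ranges over the blocks of $\sigma^*$ contained in $U$, and
- $\sigma'$ ranges over the descriptions in $\mathcal D$ that have $K$ as a block and agree with $\sigma^*$ on $K$.

In particular, $\sigma'=\sigma^*$ is always eligible. The blocks $K$ partition $U$, so we obtain a circuit in the sense of Definition 2.2. Lemmas 4.1 and 4.2 give the following by induction on $\ell$, without any assumption on the width.

**Observation 4.3.** *Every set accepted by $g_\ell(U,\sigma)$ belongs to $\mathsf{Sol}(U,\sigma)$.*

### 4.3 Every Solution Is Accepted

It remains to show that descriptions of bounded size suffice. The difficulty is that a sample excludes vertices on both sides of later cuts. We show that a sample lying mostly outside a region can be dropped inside that region. For this we need the chosen vertices to be light, and not merely non-heavy.

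**Lemma 4.4.** *Let $(U,\sigma)$ be a subproblem with a small description $\sigma=(R,\mathcal Q)$, and let $U$ have at most $2^j$ cells, where $0\le j\le\lceil\log n\rceil$. Let $Y\in\mathsf{Sol}(U,\sigma)$ be such that every vertex of $Y\setminus R$ is light for all samples in $\mathcal Q$. Then $g_{2j}(U,\sigma)$ accepts $Y$.*

*Proof.* We use induction on $j$. The statement holds if $U$ is a single cell, which covers the case $j=0$. So let $U$ have $n_U\ge2$ cells.

*Step 1: Separating.* Give each cell $C$ the weight

$$\frac{[C\subseteq U]}{n_U}+\frac{|C\cap R|}{cm}+\frac1c\sum_{Q\in\mathcal Q}Q(C),$$

where $[C\subseteq U]$ is 1 if $C\subseteq U$ and 0 otherwise. The total weight is at most 3. Let $\mathcal A$ be a partition as in Lemma 3.3. For each $B\in\mathcal A$, apply Corollary 3.7 to $B$ and $X=Y\cup R$, and obtain $R_B$ and $\mathcal Q_B$. Define

$$R^+=\bigcup_{B\in\mathcal A}R_B,\qquad\mathcal Q^+=\bigcup_{B\in\mathcal A}\mathcal Q_B,\qquad\sigma^*=(R^*,\mathcal Q^*)=(R\cup R^+,\ \mathcal Q\cup\mathcal Q^+).$$

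We have $|R^+|\le pdm$ and $|\mathcal Q^+|\le pd$, so $\sigma^*\in\mathcal D$. Since $R^*\setminus R\subseteq Y$, this description is an extension of $(U,\sigma)$. Every vertex of $Y\setminus R^*$ is light for all samples in $\mathcal Q^*$, and $Y\cup R^*=Y\cup R$. Hence $Y\in\mathsf{Sol}(U,\sigma^*)$.

By Corollary 3.7, no crossing pair of any $B\in\mathcal A$ is live for $\sigma^*$. So every block of $\sigma^*$ lies in one member of $\mathcal A$. Fix a block $K\subseteq U$ of $\sigma^*$ and let $A\in\mathcal A$ contain it. By Lemma 4.1, $Y\cap K\in\mathsf{Sol}(K,\sigma^*)$. By (1), it suffices to show that $g_{2j-1}(K,\sigma^*)$ accepts $Y\cap K$. This is clear if $K$ is a single cell. Otherwise $A$ is not a single cell, and so its weight is at most $\eta$.

*Step 2: Excluding further vertices.* Let $Z=(Y\cap A)\setminus R^*$, and let $T$ be the set of vertices outside $A$ that have no neighbor in $Z$. Lemma 3.1, applied to the complement of $A$, gives a set $T'\subseteq T$ with $|T'|\le W$ and $N(T')\cap A=N(T)\cap A$.

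Let $\mathcal T$ consist of the constant samples $(q,\dots,q)$ with $q\in T'$. A vertex is heavy for such a sample if it is adjacent to $q$, and light otherwise. Put

$$\sigma^{**}=(R^*,\ \mathcal Q^*\cup\mathcal T).$$

This is an extension of $(K,\sigma^*)$, and it belongs to $\mathcal D$. Every vertex of $Z$ is light for all samples of $\sigma^{**}$. Therefore $Y\cap K\in\mathsf{Sol}(K,\sigma^{**})$.

*Step 3: Forgetting.* We now drop the old pins outside $A$ and the old samples that have few entries in $A$. Define $\sigma'=(R',\mathcal Q')$ by

$$R'=(R\cap A)\cup R^+,\qquad\mathcal Q'=\{Q\in\mathcal Q:Q(A)>\delta/2\}\cup\mathcal Q^+\cup\mathcal T.$$

As $A$ has weight at most $\eta$, we have $|R\cap A|\le\eta cm$, and at most $2\eta c/\delta=c/4$ samples of $\mathcal Q$ are retained. Thus

$$|R'|\le\eta cm+pdm\le cm,\qquad|\mathcal Q'|\le c/4+pd+W\le c.$$

So $\sigma'$ is small. We claim that $\sigma'$ and $\sigma^{**}$ agree on $A$.

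Condition (A1) holds by definition.

For (A2), let $v\in A$. If $v$ has $d$ neighbors in $R_A$, both sides are equal to $d$. Otherwise, suppose that $v$ has a neighbor $u\in R^*\setminus R'$. Then $u\notin A$, so $(u,v)$ is a crossing pair of $A$. By Corollary 3.7(2), $u$ is heavy for a sample in $\mathcal Q_A$. But $u\in X\setminus R_A$ is light for all these samples, a contradiction. Hence $N(v)\cap R^*=N(v)\cap R'$.

For (A3), note that every sample of $\sigma'$ is a sample of $\sigma^{**}$. In view of (A1), it suffices to show the following: a vertex $u\in A$ that is heavy for a dropped sample $Q$ is also heavy for a sample in $\mathcal T$. Since $Q(A)\le\delta/2$, we have

$$Q(N(u)\setminus A)\ge\delta/2.$$

On the other hand, by Lemma 3.1, the set $N(Z)\setminus A$ is covered by the neighborhoods of at most $W$ vertices of $Z$. These vertices are light for $Q$, and so

$$Q(N(Z)\setminus A)\le W\varepsilon=\delta/4.$$

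Thus $u$ has a neighbor outside $A$ that is not in $N(Z)$. This means that $u\in N(T)\cap A=N(T')\cap A$, so $u$ is heavy for a sample in $\mathcal T$. The claim is proved.

*Step 4: Applying the induction hypothesis.* Both $\sigma'$ and $\sigma^{**}$ contain the pins $R_A$ and the samples $\mathcal Q_A$. So no crossing pair of $A$ is live for either of them. Inside $A$ they have the same live pairs, by Lemma 4.2. Consequently, they have the same blocks inside $A$.

Let $L\subseteq K$ be a block of $\sigma^{**}$. Then $L$ is a block of $\sigma'$, and the two descriptions agree on $L$. By Lemmas 4.1 and 4.2, $Y\cap L\in\mathsf{Sol}(L,\sigma')$. The set $(Y\cap L)\setminus R'$ is contained in $Z$, so its vertices are light for all samples of $\sigma'$. Moreover, $L\subseteq U\cap A$ has at most $\eta n_U\le2^{j-1}$ cells. By induction, $g_{2j-2}(L,\sigma')$ accepts $Y\cap L$.

This holds for every block $L\subseteq K$ of $\sigma^{**}$. Using the extension $\sigma^{**}$ in (1), we conclude that $g_{2j-1}(K,\sigma^*)$ accepts $Y\cap K$. ∎

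*Proof of Theorem 2.3.* We build the gates of Section 4.2 and take $g_{2\lceil\log n\rceil}(V(H),(\emptyset,\emptyset))$ as the output gate. By Observation 4.3, it accepts only solutions. If a layout of width at most $w$ exists, it accepts every solution by Lemma 4.4, as the condition on light vertices is vacuous.

There are at most $(n+1)|\mathcal D|$ subproblems, and each expression (1) has size $O(n|\mathcal D|^2)$. Blocks, extensions and agreement can be determined in polynomial time directly from their definitions, none of which involves the layout. The total time is therefore $n^{O(cm)}$. ∎

## 5 Distance Neighborhood Logic

We use the logic of [7] in the following form.

**Definition 5.1.** *Terms* are built from set variables and unary predicates by intersection, union, complement and the operators $N^r_j$, where $r,j\ge1$. The term $N^r_j(\tau)$ denotes the set of vertices $v$ such that at least $j$ vertices of $\tau$ have distance between $1$ and $r$ from $v$. A *DN formula* has the form

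$$\varphi(X_1,\dots,X_a)=\exists Y_1\cdots\exists Y_b\ \psi,$$

where $\psi$ is a Boolean combination of statements $|\tau|\le s$.

An inclusion $\tau\subseteq\tau'$ is expressed by $|\tau\cap\overline{\tau'}|\le0$. Vertex variables and adjacency can be expressed with sets of size one. We write $N$ for $N^1_1$. For example, $X\cap N(X)=\emptyset$ defines the independent sets and $\overline X\subseteq N(X)$ defines the dominating sets. All locally checkable vertex subset and partitioning problems are definable, as are their distance versions [7].

When we call a formula *fixed*, the interpretation of the predicates, the radii $r$ and the bounds $s$ may still be part of the input. The power $G^r$ joins all pairs of vertices at distance between $1$ and $r$ in $G$.

**Theorem 5.2** (Jaffke et al. [17]). *A layout of $G$ of width at most $w$ has width at most $2w$ as a layout of $G^r$, for every $r\ge1$.*

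**Theorem 5.3.** *Let $\varphi(X_1,\dots,X_a)$ be a fixed DN formula. Given $w$ and an $n$-vertex graph $G$ of mim-width at most $w$, we can compute in time $n^{O(w^4\log w)}$ a circuit on $V(G)\times\{1,\dots,a\}$ that accepts exactly the sets $\bigcup_i X_i\times\{i\}$ with $G\models\varphi(X_1,\dots,X_a)$.*

*Proof.* Let $q$ be the number of subterms of $\varphi$, counting every variable as a subterm. We construct a local system with one cell for each $v\in V(G)$. This cell contains a vertex $(v,\tau)$ for each subterm $\tau$, and a further vertex $[v,\tau]$ for each subterm of the form $\tau=N^r_j(\tau')$. For such a subterm, we join $[u,\tau]$ and $[v,\tau]$ whenever $uv\in E(G^r)$. There are no other edges. Let $d$ be the largest threshold $j$ in $\varphi$, or $1$ if there is none.

The allowed states enforce that $(v,\tau)$ is chosen exactly if $v$ belongs to the value of $\tau$. For predicates and Boolean operations, this is a condition on the chosen vertices of the cell. For $\tau=N^r_j(\tau')$ we impose two conditions:

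- $[v,\tau]$ is chosen if and only if $(v,\tau')$ is chosen;
- $(v,\tau)$ is chosen if and only if $[v,\tau]$ has at least $j$ chosen neighbors.

The solutions then correspond bijectively to the assignments of the variables $X_i$ and $Y_i$. The graph of the system is a disjoint union of isolated vertices and at most $q$ powers of $G$. By Theorem 5.2, a layout of $G$ of width at most $w$ gives a layout of the system of width at most $2qw$. As $q$ and $d$ are constants, Theorem 2.3 provides a circuit for these solutions within the claimed time.

Next we impose $\psi$. The *size vector* of a set lists, for each subterm $\tau$, how many vertices $(v,\tau)$ it contains. First split the $\wedge$-gates so that each has at most two inputs. For each gate $g$ and each $z\in\{0,\dots,n\}^q$, we create a gate $g^z$ that accepts those sets accepted by $g$ whose size vector is $z$. This is immediate for input gates and $\vee$-gates. For $g=g_1\wedge g_2$, we take the disjunction of the gates $g_1^{z'}\wedge g_2^{z''}$ over all $z'+z''=z$. The new output is the disjunction of the copies of the old output for all vectors $z$ that satisfy $\psi$. The size of the circuit grows by a factor $n^{O(q)}$.

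Finally, we remove all elements other than the vertices $(v,X_i)$ from all scopes, and replace their input gates by $\wedge$-gates without inputs. By induction, each gate now accepts exactly the restrictions of the sets that it accepted before. This realizes the existential quantifiers. ∎

## 6 Counting and Sampling

### 6.1 Algorithms

Our circuits need not follow one fixed tree, so we use the approximation scheme for general DNNF circuits.

**Theorem 6.1** (Meel and de Colnet [22]). *There is a randomized algorithm that, given a DNNF circuit and $\gamma,\beta\in(0,1)$, estimates the number of satisfying assignments with relative error at most $\gamma$, with probability at least $1-\beta$. Its running time is polynomial in the size of the circuit, $1/\gamma$ and $\log(1/\beta)$.*

Given nonnegative rational numbers $\lambda_i(v)$, the *weight* of a tuple $(X_1,\dots,X_a)$ is $\prod_i\prod_{v\in X_i}\lambda_i(v)$. Let $Z_\varphi$ be the total weight of the tuples that satisfy $\varphi$.

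**Theorem 6.2.** *Let $\varphi$ be a fixed DN formula. Given $w$, an $n$-vertex graph of mim-width at most $w$, weights of total encoding length $b$, and $\gamma\in(0,1)$, randomized algorithms perform the following tasks in time $n^{O(w^4\log w)}(b/\gamma)^{O(1)}$.*

1. *Estimate $Z_\varphi$ with relative error at most $\gamma$, with probability at least $3/4$.*
2. *If $Z_\varphi>0$, draw a satisfying tuple from a distribution within total variation distance $\gamma$ of the distribution proportional to the weights.*

*Proof.* Compute the circuit of Theorem 5.3. Consider an element $e$ of its ground set with weight $x_e/y_e$, where $x_e\ge0$ and $y_e\ge1$ are integers. Add $\lceil\log(x_e+y_e+1)\rceil$ new elements and read their subsets as binary numbers. The numbers smaller than a given bound are accepted by a circuit of polynomial size, which distinguishes the first bit where the number and the bound differ.

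Conjoin every input gate accepting $\{e\}$ with the circuit for the numbers smaller than $x_e$. Conjoin every input gate with scope $\{e\}$ that accepts $\emptyset$ with the circuit for the numbers smaller than $y_e$. After this is done for all $e$, the circuit accepts exactly $Z_\varphi\prod_ey_e$ sets. The first statement follows from Theorem 6.1.

For the second, we use self-reducibility as in [18]. An element can be forced into or out of the solution by replacing the opposite input gates with gates that accept nothing. Whether a circuit accepts any set can be decided exactly in one pass over its gates.

We decide the $an$ original elements one after another. If only one option has positive total weight, we take it. Otherwise, we estimate the total weights of both options, with relative error and failure probability $\gamma/(4an)$, and choose in proportion to the estimates. Each step contributes at most $\gamma/(an)$ to the total variation distance. ∎

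Thus, on every class of bounded mim-width, there is a fully polynomial randomized approximation scheme for the independence polynomial at arbitrary nonnegative vertex weights. The same holds for the numbers of dominating sets, maximal independent sets, perfect codes and list homomorphisms to a fixed graph, also when the sizes of the sets are prescribed. The circuit supports some deterministic tasks as well.

**Corollary 6.3.** *In the setting of Theorem 5.3, a satisfying tuple of minimum total cost, for given rational costs on $V(G)\times\{1,\dots,a\}$, can be found with $n^{O(w^4\log w)}$ arithmetic operations. All satisfying tuples can be listed with delay $n^{O(w^4\log w)}$.*

*Proof.* For optimization, evaluate the circuit with minima at the $\vee$-gates and sums at the $\wedge$-gates. For listing, decide the elements by backtracking and enter only those branches in which the circuit still accepts a set. ∎

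The mim-width is at most the linear mim-width, which in turn is at most the simultaneous interval number [4] and at most the thinness [9]. This gives the following.

**Corollary 6.4.** *Theorems 5.3 and 6.2 and Corollary 6.3 hold for graphs of simultaneous interval number or thinness at most $w$, without a representation being given.*

### 6.2 Hardness

The exponent of $n$ must depend on $w$ unless $\mathsf{FPT}=\mathsf W[1]$. Indeed, Independent Dominating Set is DN-definable and is $\mathsf W[1]$-hard when parameterized by the simultaneous interval number [4]. We now show that Theorem 6.2 cannot be made exact either.

**Theorem 6.5.** *There is a fixed DN formula $\varphi(X)$ for which counting the satisfying sets is #P-hard on interval graphs with unary predicates, even if an interval representation is given.*

*Proof.* We reduce from counting independent sets, which is #P-hard [23]. Let $F$ be a graph with vertices $1,\dots,s$ and edges $e_1,\dots,e_q$, where $q\ge1$. Put $M=q+1$. For $1\le j\le q$, define

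$$b_{j,0}=0,\qquad b_{j,i}=iM+j\quad(1\le i<s),\qquad b_{j,s}=sM.$$

Our interval graph consists of the open intervals $y_{j,i}=(b_{j,i-1},b_{j,i})$ for $1\le j\le q$ and $1\le i\le s$, and the unit intervals $(t-1,t)$ for $1\le t\le sM$. The unit interval $x_i=(iM-1,iM)$ meets $y_{j,i'}$ if and only if $i=i'$.

Let the predicates $\mathbf Y$, $\mathbf U$ and $\mathbf X$ contain all intervals $y_{j,i}$, all unit intervals, and all intervals $x_i$, respectively. Let $\mathbf E=\{y_{j,i}:i\in e_j\}$. The formula $\varphi(X)$ is

$$\exists Y\ \big(X\subseteq\mathbf X\ \wedge\ Y\subseteq\mathbf Y\ \wedge\ Y\cap N(Y)=\emptyset\ \wedge\ \mathbf U\subseteq N(Y)\ \wedge\ Y\cap\mathbf E\subseteq N(X)\big).$$

The three middle conditions say that the intervals in $Y$ tile $(0,sM)$. For $1\le i<s$, the only interval of $\mathbf Y$ that starts at $iM+j$ is $y_{j,i+1}$. So the tilings are exactly the sets $\{y_{j,1},\dots,y_{j,s}\}$. For this tiling, the last condition says that $x_i\in X$ for both ends $i$ of $e_j$.

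Hence the satisfying sets correspond to the vertex sets of $F$ that contain an edge. Their number is $2^s$ minus the number of independent sets of $F$. ∎

## 7 Conclusion

On graphs of bounded mim-width, the solutions of every DN-definable problem can be compiled into a circuit, counted approximately and sampled in polynomial time from the graph alone. The algorithm does not find a decomposition and does not verify the bound on the width. In particular, it does not answer the question from [4] on computing simultaneous interval representations. It shows that these tasks do not depend on the answer.

The main question that we leave open concerns exact counting. The proof of Theorem 6.5 relies on an existential quantifier. Independent sets, for example, can be counted exactly by dynamic programming when a layout of bounded width is given, and we do not know whether this is possible in polynomial time without one. Our circuits do not suffice, because different inputs of an $\vee$-gate may accept the same set.

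Furthermore, we have not treated the connectivity and acyclicity predicates of [7]. Finally, the exponent $O(w^4\log w)$ is much larger than the exponent $O(w)$ that is available with a decomposition, and it would be interesting to know whether any loss is necessary.

## References

1. I. Adler, G. Gottlob, and M. Grohe. Hypertree width and related hypergraph invariants. *European J. Combin.*, 28(8):2167–2181, 2007.
2. N. Alon and D. J. Kleitman. Piercing convex sets and the Hadwiger–Debrunner $(p,q)$-problem. *Adv. Math.*, 96(1):103–112, 1992.
3. M. Arenas, L. A. Croquevielle, R. Jayaram, and C. Riveros. When is approximate counting for conjunctive queries tractable? In *STOC*, 2021.
4. J. Beisegel, N. Chiarelli, E. Köhler, M. Milanič, P. Muršič, and R. Scheffler. The simultaneous interval number: A new width parameter that measures the similarity to interval graphs. In *SWAT*, 2024. arXiv:2404.10670.
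5. R. Belmonte and M. Vatshelle. Graph classes with structured neighborhoods and algorithmic applications. *Theor. Comput. Sci.*, 511:54–65, 2013.
6. B. Bergougnoux, É. Bonnet, and J. Duron. Mim-width is paraNP-complete. In *ICALP*, 2025. arXiv:2501.05638.
7. B. Bergougnoux, J. Dreier, and L. Jaffke. A logic-based algorithmic meta-theorem for mim-width. In *SODA*, pages 3282–3304, 2023.
8. B. Bergougnoux, T. Korhonen, and I. Razgon. New width parameters for independent set: One-sided-mim-width and neighbor-depth. In *WG*, 2023. arXiv:2302.10643.
9. F. Bonomo and D. de Estrada. On the thinness and proper thinness of a graph. *Discrete Appl. Math.*, 261:78–92, 2019.
10. S. Bova, F. Capelli, S. Mengel, and F. Slivovsky. On compiling CNFs into structured deterministic DNNFs. In *SAT*, 2015.
11. B.-M. Bui-Xuan, J. A. Telle, and M. Vatshelle. Fast dynamic programming for locally checkable vertex subset and vertex partitioning problems. *Theor. Comput. Sci.*, 511:66–76, 2013.
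12. A. Darwiche. Decomposable negation normal form. *J. ACM*, 48(4):608–647, 2001.
13. M. Dupré la Tour, M. Lafond, and N. Ndiaye. On the hardness of recognizing graphs of small mim-width and its variants. In *ICALP*, 2026.
14. M. Dyer, L. A. Goldberg, C. Greenhill, and M. Jerrum. The relative complexity of approximate counting problems. *Algorithmica*, 38(3):471–500, 2004.
15. M. Dyer, C. Greenhill, and H. Müller. Counting independent sets in graphs with bounded bipartite pathwidth. *Random Structures Algorithms*, 2021. arXiv:1812.03195.
16. S. Har-Peled and M. Sharir. Relative $(p,\varepsilon)$-approximations in geometry. *Discrete Comput. Geom.*, 45(3):462–496, 2011.
17. L. Jaffke, O. Kwon, T. J. F. Strømme, and J. A. Telle. Mim-width III. Graph powers and generalized distance domination problems. *Theor. Comput. Sci.*, 796:216–236, 2019.
18. M. R. Jerrum, L. G. Valiant, and V. V. Vazirani. Random generation of combinatorial structures from a uniform distribution. *Theor. Comput. Sci.*, 43:169–188, 1986.
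19. Y. Li, P. M. Long, and A. Srinivasan. Improved bounds on the sample complexity of learning. *J. Comput. Syst. Sci.*, 62(3):516–527, 2001.
20. C. Mannino, G. Oriolo, F. Ricci, and S. Chandran. The stable set problem and the thinness of a graph. *Oper. Res. Lett.*, 35(1):1–9, 2007.
21. J. Matoušek. Bounded VC-dimension implies a fractional Helly theorem. *Discrete Comput. Geom.*, 31(2):251–255, 2004.
22. K. S. Meel and A. de Colnet. #CFG and #DNNF admit FPRAS. arXiv:2406.18224.
23. J. S. Provan and M. O. Ball. The complexity of counting cuts and of computing the probability that a graph is connected. *SIAM J. Comput.*, 12(4):777–788, 1983.
24. N. Robertson and P. D. Seymour. Graph minors. XIII. The disjoint paths problem. *J. Combin. Theory Ser. B*, 63(1):65–110, 1995.
25. M. Vatshelle. *New Width Parameters of Graphs*. PhD thesis, University of Bergen, 2012.
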